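\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Sparse Fourier and Tensor-Train Approximation of Functions of Many Variables in Polynomial Time, Without Periodicity or Frequency Gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the approximation of an arbitrary function $f\in L^2([0,1]^d)$ from point evaluations. Let $\sigma_{s,N}(f)$ be the distance from $f$ to the sums of $s$ exponentials with \emph{real} frequencies in $[-N,N]^d$. We give a randomized algorithm, with sample and runtime complexity polynomial in $s$, $d$, $1/\eps$, $\log N$ and $\log(1/\delta)$, whose output $\tilde f$ satisfies
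\[
\Big(\E\,\|f-\tilde f\|^2_{L^2([0,1]^d\setminus Z)}\Big)^{1/2}\le(1+\eps)\,\sigma_{s,N}(f)+\delta\|f\|_2
\]
for a set $Z$ of expected measure at most $\eps$. Neither periodicity, nor separation of the frequencies, nor a bound on the coefficients is assumed. We also prove that the set $Z$ cannot be dropped: without it, exponentially many samples in $d$ are required.

The result follows from a theorem on arbitrary product probability spaces. With polynomially many samples, and with no incoherence, conditioning or boundedness assumption, one can compute a tensor train that is within a factor $1+\eps$ of the best tensor train of rank $r$ outside a set of expected measure $\eps$. The algorithm adds one variable at a time and keeps a small weighted set of sample points, resampled so that the expected noise energy never grows. Further consequences are best $s$-term guarantees for every orthonormal product basis, and polynomial-time approximation in the full $L^2$ norm of Barron functions and of bounded functions close to sums of ridge functions.
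\end{abstract}

\section{Introduction}

The purpose of a high-dimensional sparse Fourier transform (SFT) is to approximate a black-box function of many variables about as well as its best $s$-term approximation does, at a cost which does not grow exponentially with the dimension. Gross, Iwen, K\"ammerer and Volkmer \cite{GIKV} achieve this for periodic functions by applying one-dimensional SFTs along a rank-1 lattice.

Periodicity is a severe requirement in high dimensions. Every Fourier coefficient of the single exponential $\e^{\pi\ii(x_1+\dots+x_d)}$ on $[0,1]^d$ has modulus at most $(2/\pi)^d$. Exponentially many integer frequencies are therefore needed to capture half of its energy. For a function which is simply given on the cube, the natural benchmark is
\begin{equation}\label{eq:sigma}
\sigma_{s,N}(f):=\inf\Big\{\Big\|f-\sum_{j=1}^sc_j\,\e^{2\pi\ii\,\xi_j\cdot\circ}\Big\|_{L^2([0,1]^d)}:\ c_j\in\C,\ \xi_j\in[-N,N]^d\Big\}.
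\end{equation}
These exponentials are not orthogonal. Their frequencies may be arbitrarily close, in which case they cannot be identified from noisy data. The task is then to recover the function rather than its frequencies.

We solve this task in polynomial time in every dimension. The structure we use is that a sum of $s$ exponentials is a sum of $s$ products of univariate functions. Hence it is a \emph{tensor train} of rank at most $s$, that is, a matrix product
\begin{equation}\label{eq:tt}
g(x)=G_1(x_1)\,G_2(x_2)\cdots G_d(x_d)
\end{equation}
whose factors have at most $s$ rows and columns. The same holds for $s$-term expansions in any product basis. Our main theorem competes with all tensor trains of a given rank at once.

\subsection{Prior work}

For integer frequencies, the lattice methods of \cite{GIKV} and dimension-incremental methods such as \cite{PV} have polynomial complexity in $s$ and $d$. See \cite{CL} for recent results on finite grids. The sparse harmonic transforms of \cite{CIK,CIV} treat bounded orthonormal product bases. Their cost is polynomial in the largest supremum norm of a basis function. This norm is already $2^{d/2}$ for the Chebyshev basis, unless the number of interacting variables is restricted.

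For real frequencies, Price and Song \cite{PS} gave a robust one-dimensional SFT under a separation condition. Jin, Liu and Song \cite{JLS} extended it to $d$ variables at a cost exponential in $d$. Kalavasis, Kothari, Li and Zampetakis \cite{KKLZ} obtained a polynomial cost, again for separated frequencies. Without separation, Chen, Kane, Price and Song \cite{CKPS} achieved the error $\mathcal O(\sigma_{s,N}(f)+\delta\|f\|_2)$ in polynomial time for $d=1$, with later improvements in \cite{SSWZ,CCSW}. Like ours, their approximant is allowed more than $s$ terms. We know of no earlier algorithm without separation whose cost is polynomial in both $s$ and $d$.

The TT-SVD of Oseledets \cite{O} computes a quasi-optimal tensor train, but reads the whole tensor. Cross approximation \cite{OT} reads few entries. Its error bounds \cite{Sav,Qin}, however, presuppose well-chosen index sets. The methods closest to ours are those of Nouy \cite{N} and of Haberstich, Nouy and Perrin \cite{HNP}. They build nested subspaces from sampled sections of $f$, in the latter case with weighted least squares, and we follow this general design. Their analysis makes assumptions on the quality of the empirical principal components, and its constants accumulate from one level to the next. That small supports obstruct sampling methods even in rank one is known from Novak and Rudolf \cite{NR}.

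Related results appear in learning theory. Exact tensor trains can be learned with queries as multiplicity automata \cite{BBBKV}. Low-rank sequence models are learned to additive error in \cite{LM,GLS}. Given copies of a quantum state, Bakshi et al.\ \cite{Bak} compete with the best matrix product state up to an additive error by sweeping with an enlarged rank. We use the same enlargement. The new difficulty here is to obtain a \emph{relative} error from point values of a function which may vary over arbitrarily many orders of magnitude.

\subsection{Main contributions}

The results are as follows. In the first three, the error is measured outside a set of expected measure at most $\eps$.
\begin{itemize}
\item We compete with the best sum of $s$ exponentials with \textbf{arbitrary real frequencies}, up to a factor $1+\eps$ and an additive term $\delta\|f\|_2$. The cost is \textbf{polynomial in $s$ and $d$} and polylogarithmic in the bandwidth and in $1/\delta$ (Corollary~\ref{cor:fourier}).
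\item We compete with the \textbf{best tensor train of rank $r$} built from $N$ basis functions per variable, up to a factor $1+\eps$ and with no additive term, for \textbf{every} $f\in L^2$. For fixed $d$ and $\eps$ the number of samples is $\mathcal O(r^2N)$ up to logarithms, the size of one factor in \eqref{eq:tt} (Corollary~\ref{cor:tt}).
\item In particular, we obtain best $s$-term guarantees in \textbf{every orthonormal product basis}, with no dependence on supremum norms (Corollary~\ref{cor:tt}).
\item For bounded $f$ we obtain additive bounds on the whole domain. \textbf{Barron functions} can thus be approximated from point values in time polynomial in $d$ and $1/\eps$ (Corollary~\ref{cor:barron}). One can likewise compete with \textbf{sums of ridge functions} (Corollary~\ref{cor:ridge}).
\item The exceptional set is \textbf{necessary}. A guarantee of the form in \cite{CKPS} on the whole cube requires $\e^{\Omega(d)}$ samples, already for $s=d+1$ and $N=1$ (Theorem~\ref{thm:lower}).
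\end{itemize}
The output is a tensor train of polynomially larger rank, not a list of $s$ frequencies. The samples are chosen adaptively, and the exponents in our bounds are large. For functions that are sparse in the integer Fourier basis, the methods of \cite{GIKV} remain much faster.

\subsubsection*{Overview of the methods and related theory}

After treating $\ell$ variables, the algorithm holds a few weighted points in those variables, and a linear rule which reconstructs $f(\cdot,y)$ from its values at these points for most values $y$ of the remaining variables. To add a variable, it samples a few sections $f(\cdot,y_j)$, fits them in the new variable, and resamples the points by the leverage scores of the fitted sections. Three facts keep the errors from being multiplied $d$ times.

First, the resampling is unbiased, as in a particle filter \cite{DM}. The expected weighted energy of the noise at the current points therefore equals its energy on the whole domain, wherever the points have moved.

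Second, a new random section of a rank-$r$ function is usually a combination of the sampled sections with small coefficients. This follows from exchangeability alone and needs no moment or conditioning bound. The sections for which it fails are the main source of the exceptional set.

Third, the factors of the output are isometries. The parts discarded in different steps are orthogonal, so the noise is charged only once.

As in \cite{GIKV}, the analysis is modular in the univariate routine. Inserting a one-dimensional SFT gives the logarithmic dependence on the bandwidth.

\subsection{Organization}

Section~\ref{sec:notation} fixes notation and the cost model. Section~\ref{sec:1d} proves the least squares and one-dimensional Fourier results that we need. Section~\ref{sec:main} contains the algorithm, its analysis and the corollaries. Section~\ref{sec:lower} proves the lower bound.

\section{Notation and assumptions}\label{sec:notation}

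\subsection{Multivariate}

Let $(X,\mu)$ be the product of probability spaces $(X_\ell,\mu_\ell)$, $1\le\ell\le d$. We write $(X_{>\ell},\mu_{>\ell})$ for the product of the factors with index above $\ell$. An empty product is a single point of mass one. The input is a fixed measurable function $f:X\to\C$ with $\|f\|_2<\infty$. The orthogonal projection onto a subspace $S$ is $P_S$, and $\|\cdot\|_{\rm HS}$ is the Hilbert--Schmidt norm. An operator which acts on some of the variables is applied to functions of more variables by holding the others fixed.

Each $L^2(\mu_\ell)$ comes with a finite orthonormal system $(\phi_{\ell,k})_k$. Let $\mathcal T(r,n)$ be the set of functions \eqref{eq:tt} such that, for every $\ell$,
\begin{itemize}
\item $G_\ell$ has size $r_{\ell-1}\times r_\ell$, where $r_0=r_d=1$ and $r_\ell\le r$, and
\item the entries of $G_\ell$ lie in $\spn\{\phi_{\ell,k}:k\in K_\ell\}$ for some index set with $|K_\ell|\le n$.
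\end{itemize}
The sets $K_\ell$ are not known to the algorithm.

We count exact arithmetic operations. Evaluating $f$, an elementary function or a $\phi_{\ell,k}$ has unit cost. So does drawing a point from $\mu_\ell$, from $|\phi_{\ell,k}|^2\mu_\ell$, or uniformly from $[0,1]$.

\subsection{Univariate}

An \emph{$(n,\theta,\delta)$-identifier} for an orthonormal system $(\phi_k)_k$ is a randomized routine $\mathcal A$ which samples a univariate function $h\in L^2$ and returns an index set $K'$ with the following property. Whenever $h=g+e$ with $g\in\spn\{\phi_k:k\in K\}$ and $|K|\le n$, we have
\begin{equation}\label{eq:ident}
\sum_{k\in K\setminus K'}|\langle h,\phi_k\rangle|^2\le\theta\big(\|e\|_2^2+\delta^2\|g\|_2^2\big)
\end{equation}
with probability at least $1-\theta$. Returning all indices is an identifier with $\delta=0$.

On $\T=\R/\Z$ we write $\hat h_k$ for the Fourier coefficients of $h$, and $|z|_\T$ for the distance from $z$ to $\Z$.

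\section{Least squares and one-dimensional sparse Fourier results}\label{sec:1d}

We begin with the optimal weighted least squares method of Cohen and Migliorati \cite{CM}, in the form needed below. For $J\ge1$ and $0<\eta\le1/2$ put
\[
m(J,\eta):=\big\lceil 8J\eta^{-2}\log(2J/\eta)\big\rceil .
\]

\begin{lem}\label{lem:ls}
Let $\lambda$ be a finite nonzero measure and let $S\subset L^2(\lambda)$ have dimension at most $J$. A randomized procedure $\mathrm{LS}(\lambda,S,J)$ returns a measure $\lambda'$ with at most $m(J,\eta)$ atoms and a linear map $B:L^2(\lambda')\to S$ such that:
\begin{enumerate}
\item $\E\int h\,d\lambda'=\int h\,d\lambda$ for every measurable $h\ge0$;
\item $\|B\|\le1+\eta$;
\item the procedure succeeds with probability at least $1-\eta$, and $B=0$ otherwise;
\item $\E\big[\|Bh-P_Sh\|^2\,\one_{\rm success}\big]\le\eta^2\dist(h,S)^2$ for every $h\in L^2(\lambda)$.
\end{enumerate}
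\end{lem}

\begin{proof}
Let $m=m(J,\eta)$, let $|\lambda|$ be the total mass, and let $(b_j)$ be an orthonormal basis of $S$. Put
\[
p:=\frac1{2|\lambda|}+\frac{\sum_j|b_j|^2}{2\dim S}.
\]
If $S=\{0\}$, take $p=1/|\lambda|$ and $B=0$, and declare success. Draw $x_1,\dots,x_m$ independently from $p\lambda$, and let $\lambda'$ place mass $1/(mp(x_i))$ at each $x_i$. This gives (1).

Declare success if the Gram matrix $W$ of $(b_j)$ in $L^2(\lambda')$ satisfies $W\succeq(1-\eta)I$. In that case let $B$ be the $L^2(\lambda')$-orthogonal projection onto $S$. Then $\|B\|\le(1-\eta)^{-1/2}\le1+\eta$.

The matrix $W$ has mean $I$ and is a sum of independent positive semidefinite matrices of norm at most $2J/m$. The matrix Chernoff inequality \cite{T} bounds the failure probability by $J\exp(-\eta^2m/(4J))\le\eta$.

Finally, let $u=h-P_Sh$. On success, $Bh-P_Sh=Bu$ has the coefficient vector $W^{-1}(\langle u,b_j\rangle_{\lambda'})_j$, and $\|W^{-1}\|\le2$. Each $\langle u,b_j\rangle_{\lambda'}$ is an average of $m$ independent centered variables. Hence
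\[
\E\sum_j|\langle u,b_j\rangle_{\lambda'}|^2=\frac1m\int|u|^2\,\frac{\sum_j|b_j|^2}{p}\,d\lambda\le\frac{2J}m\|u\|^2 .
\]
Since $8J/m\le\eta^2$, property (4) follows.
\end{proof}

Next we give an identifier for the Fourier system. It combines standard filtering, as in \cite{HIKP}, with a bitwise form of the phase encoding used in \cite{GIKV}. We include the proof because our noise is only square integrable.

\begin{thm}[Identifier for the Fourier system]\label{thm:ident}
Let $n,N\ge1$ and $\theta,\delta\in(0,1)$. The system $(\e^{2\pi\ii kt})_{|k|\le N}$ on $\T$ has an $(n,\theta,\delta)$-identifier whose number of samples, runtime and output size are polynomial in $n$, $1/\theta$, $\log(2N)$ and $\log(2/\delta)$.
\end{thm}

\begin{proof}
Put $J=\lceil\log_2(2N+1)\rceil$ and $b=\lceil400(J+1)n^2/\theta^2\rceil$. Let $q$ be the least integer with $4^{-q}\le\delta^2/b$. Define
\[
\Psi(z):=\Big(\frac1b\sum_{j=0}^{b-1}\e^{2\pi\ii jz}\Big)^q=\sum_{0\le j<bq}\psi_j\e^{2\pi\ii jz}.
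\]
The $\psi_j$ are nonnegative and sum to one. Thus $|\Psi|\le1$, and $|\Psi(z)|\ge3/4$ if $|z|_\T\le1/(26bq)$. Summing the geometric series shows that $|\Psi(z)|\le2^{-q}$ if $|z|_\T\ge1/b$.

Draw $u,v\in\T$ independently and uniformly. For each of the $13bq$ multiples $\alpha\in\T$ of $1/(13bq)$, evaluate
\[
h_\alpha(t):=\sum_j\psi_j\e^{-2\pi\ii j\alpha}h(t+jv)
\]
at $t=u+2^{-i}$ for $0\le i\le J$. The Fourier coefficients of $h_\alpha$ are $\hat h_k\Psi(kv-\alpha)$. Each $\alpha$ proposes one frequency $k$ as follows. Given $k\bmod2^{i-1}$, there are two possible values of $k/2^i\bmod1$. Choose the one nearer to $\frac1{2\pi}\arg\big(h_\alpha(u+2^{-i})/h_\alpha(u)\big)$. After $J$ steps, return the representative in $[-N,N]$ if there is one. If a phase is undefined, return nothing for this $\alpha$.

Let $h=g+e$ and $K$ be as in \eqref{eq:ident}, and put $\tau^2=\|e\|_2^2+\delta^2\|g\|_2^2$. It suffices to show that each $k\in K$ with $|\hat h_k|^2>\theta\tau^2/n$ is missed with probability at most $\theta/n$.

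Fix such a $k$ and take $\alpha$ nearest to $kv$. Say that $k'\ne k$ \emph{collides} if $|(k'-k)v|_\T<2/b$. This has probability $4/b$. If $k'$ does not collide, then $|\Psi(k'v-\alpha)|\le2^{-q}$. Except with probability $4n/b$, no element of $K$ collides. In that case the terms of $h_\alpha$ other than the $k$th have energy at most
\[
4^{-q}\|h\|_2^2+\sum_{k'\notin K,\ k'\text{ collides}}|\hat h_{k'}|^2 .
\]
The expectation of this expression is at most $2\tau^2/b+4\|e\|_2^2/b\le6\tau^2/b$.

By Markov's inequality, these terms sum to at most $|\hat h_k|/8$ in modulus at all $J+1$ evaluation points, except with a further probability $384(J+1)n/(b\theta)$. The $k$th term has modulus at least $3|\hat h_k|/4$, so every phase is then perturbed by less than $\pi/8$. Each value $k/2^i\bmod1$ is therefore estimated within $1/8$, and all $J$ choices are correct. The total failure probability is at most $388(J+1)n/(b\theta)\le\theta/n$.
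\end{proof}

The last lemma passes from real to integer frequencies. The use of a window for this purpose follows \cite{CKPS}. It is important that the bound involves only the norm of the function, and not its coefficients.

\begin{lem}\label{lem:window}
Let $s\ge1$ and $\kappa,\zeta\in(0,1/2)$. There are an explicit spline $\chi:[0,1]\to[0,1]$, equal to one on $[\kappa,1-\kappa]$, and a number
\[
\Delta=\mathcal O\big(\kappa^{-1}(s+\log(1/(\kappa\zeta)))\big)
\]
with the following property. Let $\xi_1,\dots,\xi_s\in\R$, and let $P$ be the Fourier projection in $L^2([0,1])$ onto the integers within distance $\Delta$ of some $\xi_j$. Then
\[
\|(I-P)(\chi u)\|_2\le\zeta\|u\|_2\qquad\text{for all }u\in\spn\{\e^{2\pi\ii\xi_jt}:j\le s\}.
\]
\end{lem}

\begin{proof}
Let $q$ be the least integer with $q\ge2s$ and $2^{-q}\sqrt{12sq/\kappa}\le\zeta$, and put $\Delta=12q/\kappa$. Let $A$ be convolution on $\R$ with the uniform probability density on $[-\kappa/(2q),\kappa/(2q)]$. Put $I_0=[\kappa/2,1-\kappa/2]$ and $\chi=A^q\one_{I_0}$. This spline is supported in $[0,1]$, equals one on $[\kappa,1-\kappa]$, and can be evaluated in time polynomial in $q$.

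Fix an integer $k$ with $D_k:=\min_j|k-\xi_j|>\Delta$, and put $w(t)=u(t)\e^{-2\pi\ii kt}$. The $k$th Fourier coefficient of $\chi u$ is $\int_{I_0}A^qw$. The operator $A$ multiplies the $j$th exponential in $w$ by a number $z_j$ with
\[
|z_j|\le\frac q{\pi\kappa D_k}\le a:=\frac{\Delta}{36D_k}\le\frac1{36}.
\]
Let $p$ be the Newton interpolation polynomial of $z^q$ at the nodes $z_1,\dots,z_s$, with repetitions allowed:
\[
p(z)=\sum_{j=0}^{s-1}H_{q-j}(z_1,\dots,z_{j+1})\prod_{i\le j}(z-z_i).
\]
Here $H_{q-j}$ is the sum of all $\binom qj$ monomials of degree $q-j$ in its arguments. We have $A^qw=p(A)w$. The absolute values of the coefficients of $p$ sum to at most
\[
\sum_{j<s}\binom qj a^{q-j}2^j\le3^qa^{q/2+1}\le2^{-q}a .
\]
Also $|\int_{I_0}A^jw|\le\int_0^1|w|\le\|u\|_2$ for $j\le q$. The $k$th coefficient therefore has modulus at most $2^{-q}\|u\|_2\,\Delta/(36D_k)$. To finish, note that
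\[
\sum_{k:\,D_k>\Delta}\frac{\Delta^2}{36^2D_k^2}\le\frac{2s}{36^2}\sum_{j\ge0}\frac{\Delta^2}{(\Delta+j)^2}\le s\Delta. \qedhere
\]
\end{proof}

\section{Fast multivariate approximation}\label{sec:main}

We now give the multivariate algorithm. It is followed by a recovery theorem valid for any identifier, and then by the corollaries for particular systems.

\subsection{A dimension-incremental sweep with resampling}

After pass $\ell$ the algorithm holds an atomic measure $\nu_\ell$ on $X_1\times\dots\times X_\ell$ and a linear map $L_\ell:L^2(\nu_\ell)\to\C^{R_\ell}$. It also holds matrix-valued functions $U_1,\dots,U_\ell$. The aim is that
\[
f(x_1,\dots,x_\ell,y)\approx U_1(x_1)\cdots U_\ell(x_\ell)\,L_\ell f(\cdot,y)
\]
at most points. The function $U_\ell$ has size $R_{\ell-1}\times R_\ell$, and its columns are orthonormal in $L^2(\mu_\ell;\C^{R_{\ell-1}})$. We identify it with an isometry from $\C^{R_\ell}$ into that space. Spaces of dimension zero are allowed and lead to the output $0$.

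\begin{algorithm}[ht]
\caption{Tensor-Train Approximation by Unbiased Resampling}\label{alg}
\begin{algorithmic}[1]
\REQUIRE Point access to $f\in L^2(\mu)$, integers $r,n\ge1$, numbers $\eps\in(0,1)$ and $\delta\in[0,1)$, and for each variable an $(n,\theta,\delta)$-identifier $\mathcal A_\ell$, with $\theta$ as in Line~\ref{l:par}.
\ENSURE A tensor train $\tilde f$ of rank at most $2R$.
\STATE $\eta\gets\eps/(100d)$, \ $R\gets\lceil r/\eta^3\rceil$, \ $m\gets m(4R,\eta)$, \ $\theta\gets\eta^2/(2mR)$.\label{l:par}
\STATE Let $\nu_0$ be the unit mass at the empty tuple, $R_0=1$, and $L_0$ the identity on $\C$.
\FOR{$\ell=1,\dots,d$}
\STATE Draw $y_1,\dots,y_{2R}$ independently from $\mu_{>\ell}$.
\STATE Run $\mathcal A_\ell$ on $f(p,\cdot,y_j)$ for every atom $p$ of $\nu_{\ell-1}$ and every $j$. Let $K'$ be the union of the outputs, and $V\gets\spn\{\phi_{\ell,k}:k\in K'\}$.\label{l:id}
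\STATE Let $T$ be the map returned by $\mathrm{LS}(\mu_\ell,V,\max(1,|K'|))$.\label{l:T}
\STATE Define $w_j\in L^2(\nu_{\ell-1})\otimes V$ by $w_j(p,\cdot)\gets Tf(p,\cdot,y_j)$ for $j\le2R$.
\STATE Let the $R_\ell$ columns of $U_\ell$ be an orthonormal basis of $\spn\{L_{\ell-1}w_j:j\le2R\}$.
\STATE $M\gets U_\ell^*L_{\ell-1}$, a map from $L^2(\nu_{\ell-1}\otimes\mu_\ell)$ to $\C^{R_\ell}$.
\STATE $S\gets\spn\{w_j:j\le2R\}+\ran M^*$.
\STATE $(\nu_\ell,B)\gets\mathrm{LS}(\nu_{\ell-1}\otimes\mu_\ell,S,4R)$ and $L_\ell\gets MB$.\label{l:B}
\ENDFOR
\STATE Return $\tilde f(x)=U_1(x_1)\cdots U_d(x_d)\,L_df$.
\end{algorithmic}
\end{algorithm}

\subsubsection{Analysis of Algorithm~\ref{alg}}

Lemma~\ref{lem:ls} and induction on $\ell$ give two facts which hold whether or not the individual draws succeed. First,
\begin{equation}\label{eq:L}
\|L_\ell\|\le(1+\eta)^\ell\le2 .
\end{equation}
Second, for every fixed measurable $h\ge0$ on $X$,
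\begin{equation}\label{eq:unbiased}
\E\int h\,d(\nu_\ell\otimes\mu_{>\ell})=\int h\,d\mu .
\end{equation}

Fix $g\in\mathcal T(r,n)$ and put $e=f-g$. We first study pass $\ell$ conditionally on the earlier passes. Write $L=L_{\ell-1}$, $U=U_\ell$, $D=I-UU^*$ and $\mathcal H=L^2(\nu_{\ell-1}\otimes\mu_\ell)$. For $y\in X_{>\ell}$, let $f_y,g_y,e_y\in\mathcal H$ be the sections obtained by fixing the last $d-\ell$ variables at $y$. Put
\[
\tau^2=\tau_\ell^2:=\int\big(\|e_y\|_{\mathcal H}^2+\delta^2\|g_y\|_{\mathcal H}^2\big)\,d\mu_{>\ell}(y).
\]
This is almost surely finite by \eqref{eq:unbiased}.

\begin{lem}[One pass]\label{lem:pass}
Let $y\sim\mu_{>\ell}$ be independent of the algorithm, and take probabilities over $y$ and pass $\ell$. There is an event $\mathcal G_\ell$ of probability at least $1-5\eta$, determined by $y$ and the first $\ell$ passes, such that
\begin{align}
\E\big[\|DLf_y\|^2\one_{\mathcal G_\ell}\big]&\le\E\|DLe_y\|^2+35\eta\tau^2,\label{eq:a}\\
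\E\big[\|Mf_y-L_\ell f_y\|^2\one_{\mathcal G_\ell}\big]&\le64\eta^2\tau^2,\label{eq:b}\\
\big(\E\|L_\ell e_y\|^2\big)^{1/2}&\le\big(\E\|Me_y\|^2\big)^{1/2}+2\eta\tau.\label{eq:c}
\end{align}
\end{lem}

\begin{proof}
\emph{Step 1: most sections are combinations of the first $R$ sampled ones.}
By \eqref{eq:tt}, all the $g_y$ lie in a subspace $\Gamma\subset L^2(\nu_{\ell-1})\otimes\spn\{\phi_{\ell,k}:k\in K_\ell\}$ of dimension at most $r$. Put $y_0=y$. Let $\mathbf G,\mathbf E:\C^{R+1}\to\mathcal H$ have the columns $g_{y_j}$ and $e_{y_j}$, $0\le j\le R$. Let $\Pi$ be the orthogonal projection onto $(\ker\mathbf G)^\perp$, and let $v$ be column $0$ of $I-\Pi$. Then $\mathbf Gv=0$ and $\tr\Pi\le r$. Since $y_0,\dots,y_R$ are exchangeable,
\begin{equation}\label{eq:exch}
\E\,\Pi_{00}\le\frac r{R+1},\qquad \E\|\mathbf Ev\|^2=\frac{\E\|\mathbf E(I-\Pi)\|_{\rm HS}^2}{R+1}\le\tau^2 .
\end{equation}
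Given $y_1,\dots,y_R$, let $Y$ be the set of those $y$ for which $\Pi_{00}\le1/2$ and $\|\mathbf Ev\|^2\le\tau^2/\eta$. By Markov's inequality, $\Pr(y\notin Y)\le2r/R+\eta\le2\eta$.

For $y\in Y$ define $a_j(y)=\Pi_{j0}/(1-\Pi_{00})$ for $1\le j\le R$, and
\[
\pi(y):=\sum_{j=1}^Ra_j(y)f_{y_j},\qquad\rho(y):=f_y-\pi(y)=\frac{\mathbf Ev}{1-\Pi_{00}} .
\]
For $y\notin Y$ set $a_j(y)$, $\pi(y)$ and $\rho(y)$ to zero. Using $\sum_{j\ge1}|\Pi_{j0}|^2=\Pi_{00}(1-\Pi_{00})$ and \eqref{eq:exch}, we get
\begin{equation}\label{eq:rho}
\sum_j|a_j(y)|^2\le1,\qquad\E\|\rho(y)\|^2\le4\tau^2,\qquad\|\rho(y)\|^2\le4\tau^2/\eta .
\end{equation}

\emph{Step 2: accuracy of the univariate fits.}
Let $P$ and $P'$ be the projections of $\mathcal H$ onto $L^2(\nu_{\ell-1})\otimes\spn\{\phi_{\ell,k}:k\in K_\ell\cup K'\}$ and $L^2(\nu_{\ell-1})\otimes V$, respectively. Let $\mathcal S$ be the event that Line~\ref{l:T} succeeds and that every call in Line~\ref{l:id} satisfies \eqref{eq:ident} for the decomposition $f=g+e$. There are at most $2mR$ calls, so $\Pr(\mathcal S)\ge1-2\eta$. Summing \eqref{eq:ident} over the atoms with their weights gives
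\begin{equation}\label{eq:missed}
\E\Big[\sum_{j=1}^{2R}\|(P-P')f_{y_j}\|^2\one_{\mathcal S}\Big]\le2R\theta\tau^2\le\eta^2\tau^2 .
\end{equation}
Only the success of the identifier calls is used in \eqref{eq:missed}.

Consider $h=\sum_{j\le2R}c_jf_{y_j}$, where the $c_j$ depend only on $y,y_1,\dots,y_{2R}$ and $\sum_j|c_j|^2\le2$. By orthogonality,
\[
\|Ph-Th\|^2=\|(P-P')h\|^2+\|P'h-Th\|^2 .
\]
Apply Lemma~\ref{lem:ls}(4) at each atom. The mean of the last term over Line~\ref{l:T}, restricted to success, is at most $\eta^2(\|(I-P)h\|^2+\|(P-P')h\|^2)$. With Cauchy--Schwarz and \eqref{eq:missed}, we obtain
\[
\E\big[\|Ph-Th\|^2\one_{\mathcal S}\big]\le4\eta^2\tau^2+\eta^2\,\E\|(I-P)h\|^2 .
\]
We use this in two cases. For $h=\pi(y)$ we have $\|(I-P)h\|\le\|e_y\|+\|\rho(y)\|$, because $(I-P)g_y=0$. For $h=\rho(y_j)$ with $j>R$ we have $\|(I-P)h\|\le\|\rho(y_j)\|$. By \eqref{eq:rho},
\begin{equation}\label{eq:fit}
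\E\big[\|Ph-Th\|^2\one_{\mathcal S}\big]\le13\eta^2\tau^2\qquad\text{for }h=\pi(y),\ \rho(y_{R+1}),\dots,\rho(y_{2R}).
\end{equation}

Let $\mathcal G_\ell$ be the event that $y\in Y$, that $\mathcal S$ holds, and that Line~\ref{l:B} succeeds. It has probability at least $1-5\eta$.

\emph{Step 3: the discarded part.}
Let $Q$ be the projection onto $DL\Gamma$. It has rank at most $r$ and satisfies $Q=QD$. Since $(D-Q)Lg_y=0$,
\begin{equation}\label{eq:split}
\|DLf_y\|^2=\|QLf_y\|^2+\|(D-Q)Le_y\|^2\le\|QLf_y\|^2+\|DLe_y\|^2 .
\end{equation}
The range of $Q$ lies in $L\Gamma+\ran U$, so it involves only those $\phi_{\ell,k}$ with $k\in K_\ell\cup K'$. As $L$ does not act on variable $\ell$, it follows that $QL=QLP$. Moreover, $QLTh=0$ for every $h$ in the span of $f_{y_1},\dots,f_{y_{2R}}$, because $LTh\in\ran U$. Thus $QLh=QL(Ph-Th)$ for such $h$. By \eqref{eq:L},
\begin{equation}\label{eq:Qh}
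\E\big[\|QLh\|^2\one_{\mathcal S}\big]\le52\eta^2\tau^2\qquad\text{for every $h$ listed in \eqref{eq:fit}.}
\end{equation}

To pass from the $\rho(y_j)$ to $\rho(y)$, we compare covariance operators. This is the argument behind adaptive column sampling \cite{DRVW}. Put
\[
\Sigma:=\int\rho(y')\rho(y')^*\,d\mu_{>\ell}(y'),\qquad\Sigma':=\frac1R\sum_{j=R+1}^{2R}\rho(y_j)\rho(y_j)^* .
\]
Given $y_1,\dots,y_R$, the summands are independent with mean $\Sigma$. By \eqref{eq:rho},
\[
\E\|\Sigma-\Sigma'\|_{\rm HS}^2\le\frac{\E\|\rho(y)\|^4}R\le\frac{16\tau^4}{\eta R}\le\frac{16\eta^2\tau^4}r .
\]
The operator $A=L^*QL$ satisfies $\|A\|_{\rm HS}\le4\sqrt r$. Neither $A$ nor $\mathcal S$ depends on $y$. Therefore
\begin{align*}
\E\big[\|QL\rho(y)\|^2\one_{\mathcal S}\big]&=\E\big[\tr(A\Sigma)\one_{\mathcal S}\big]\\
&\le\E\big[\tr(A\Sigma')\one_{\mathcal S}\big]+4\sqrt r\,\E\|\Sigma-\Sigma'\|_{\rm HS}\le52\eta^2\tau^2+16\eta\tau^2 ,
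\end{align*}
where we used \eqref{eq:Qh}. On $\mathcal G_\ell$ we have $f_y=\pi(y)+\rho(y)$. Using \eqref{eq:Qh} once more, and $\eta\le1/100$,
\[
\E\big[\|QLf_y\|^2\one_{\mathcal G_\ell}\big]\le208\eta^2\tau^2+32\eta\tau^2\le35\eta\tau^2 .
\]
Together with \eqref{eq:split}, this proves \eqref{eq:a}.

\emph{Step 4: the resampling error.}
Since $\ran M^*\subset S$, we have $M=MP_S$. Hence $Mh-L_\ell h=M(P_Sh-Bh)$ for every $h\in\mathcal H$. As $\|M\|\le2$, Lemma~\ref{lem:ls}(4) gives
\begin{equation}\label{eq:resample}
\E\big[\|Mh-L_\ell h\|^2\one_{\rm success}\big]\le4\eta^2\dist(h,S)^2 ,
\end{equation}
where the expectation is over Line~\ref{l:B} alone.

Take $h=e_y$ in \eqref{eq:resample}, and use $\dist(e_y,S)\le\|e_y\|$. Since $L_\ell=0$ on failure, the triangle inequality gives \eqref{eq:c}.

For \eqref{eq:b} take $h=f_y$ with $y\in Y$. We have $T\pi(y)\in S$ and
\[
f_y-T\pi(y)=(I-P)e_y+P\rho(y)+\big(P\pi(y)-T\pi(y)\big).
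\]
By \eqref{eq:rho} and \eqref{eq:fit},
\[
\Big(\E\big[\dist(f_y,S)^2\one_{\mathcal S}\one_{y\in Y}\big]\Big)^{1/2}\le\tau+2\tau+\sqrt{13}\,\eta\tau\le4\tau .
\]
Inserting this into \eqref{eq:resample} proves \eqref{eq:b}.
\end{proof}

\begin{thm}[General recovery result for Algorithm~\ref{alg}]\label{thm:main}
For every $f\in L^2(\mu)$ and every $g\in\mathcal T(r,n)$ there is a random set $Z\subset X$ with $\E\,\mu(Z)\le\eps$ such that the output of Algorithm~\ref{alg} satisfies
\[
\E\,\|f-\tilde f\|_{L^2(X\setminus Z)}^2\le(1+\eps)\|f-g\|_2^2+\delta^2\|g\|_2^2 .
\]
Suppose that the sets $K'$ in Line~\ref{l:id} have at most $\bar n\ge1$ elements. Then the algorithm makes at most $2dmR$ identifier calls and at most $2dmR\cdot m(\bar n,\eta)+m$ further evaluations of $f$. Its expected number of other operations is polynomial in $d$, $r$, $\bar n$ and $1/\eps$.
\end{thm}

\begin{proof}
Put $\bar\tau^2=\|e\|_2^2+\delta^2\|g\|_2^2$. By \eqref{eq:unbiased}, $\E\tau_\ell^2=\bar\tau^2$ for every $\ell$. We may therefore average Lemma~\ref{lem:pass} over the earlier passes and replace $\tau$ by $\bar\tau$, using Minkowski's inequality for \eqref{eq:c}. From now on, expectations are over the whole run and an independent point $x\sim\mu$. In pass $\ell$ we take $y=(x_{\ell+1},\dots,x_d)$, and we write $D_\ell,M_\ell$ for the operators of that pass.

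We first show that the noise is discarded only once. Put
\[
b_\ell^2:=\E\|D_\ell L_{\ell-1}e_y\|^2,\qquad c_\ell^2:=\E\|L_\ell e_y\|^2,\qquad c_0:=\|e\|_2 .
\]
Since $U_\ell$ is an isometry, $c_{\ell-1}^2=b_\ell^2+\E\|M_\ell e_y\|^2$. By \eqref{eq:c}, the quantity $(b_1^2+\dots+b_\ell^2+c_\ell^2)^{1/2}$ therefore increases by at most $2\eta\bar\tau$ in each pass. Thus
\begin{equation}\label{eq:once}
\Big(\sum_{\ell=1}^db_\ell^2\Big)^{1/2}\le\|e\|_2+2d\eta\bar\tau .
\end{equation}

Next define the error after pass $\ell$ by
\[
z_\ell(x_{\ell+1},\dots,x_d):=L_\ell f_y-U_{\ell+1}(x_{\ell+1})\cdots U_d(x_d)L_df .
\]
Then $z_0=f-\tilde f$ and $z_d=0$. In $L^2(\mu_\ell;\C^{R_{\ell-1}})$ we have the orthogonal decomposition
\[
z_{\ell-1}(\cdot,y)=D_\ell L_{\ell-1}f_y+U_\ell\big(z_\ell(y)+M_\ell f_y-L_\ell f_y\big).
\]
Let $A_\ell^2:=\E[\|z_\ell\|^2\one_{\mathcal G_{\ell+1}\cap\dots\cap\mathcal G_d}]$. The event $\mathcal G_\ell\cap\dots\cap\mathcal G_d$ does not depend on $x_\ell$, so we may integrate over $x_\ell$ first. Then \eqref{eq:a} and \eqref{eq:b} give
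\[
A_{\ell-1}^2\le\big(b_\ell^2+35\eta\bar\tau^2\big)+\big(A_\ell+8\eta\bar\tau\big)^2 .
\]
Downward induction from $A_d=0$, together with \eqref{eq:once}, yields
\[
A_0\le\Big(\big(\|e\|_2+2d\eta\bar\tau\big)^2+35d\eta\bar\tau^2\Big)^{1/2}+8d\eta\bar\tau .
\]
Since $\|e\|_2\le\bar\tau$ and $d\eta=\eps/100$, squaring gives
\[
A_0^2\le\|e\|_2^2+60d\eta\bar\tau^2\le(1+\eps)\|e\|_2^2+\delta^2\|g\|_2^2 .
\]
Let $Z$ be the set of those $x$ for which some $\mathcal G_\ell$ fails. Then $A_0^2$ is the left side of the claimed bound, and $\E\,\mu(Z)\le5d\eta\le\eps$.

The evaluation counts can be read off the algorithm. All linear algebra in pass $\ell$ takes place in $L^2(\nu_{\ell-1})\otimes V$ and $\C^{R_{\ell-1}}\otimes V$, which have polynomial dimension. Lemma~\ref{lem:ls} requires samples from densities $|b|^2$ with $b\in L^2(\nu_{\ell-1})\otimes V$. To obtain one, choose the atom $p$ from its marginal. Then draw $t$ by rejection from the uniform mixture of the measures $|\phi_{\ell,k}|^2\mu_\ell$, $k\in K'$. By Cauchy--Schwarz this takes at most $\bar n$ trials on average.
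\end{proof}

\begin{rem}
The set $Z$ belongs to the analysis and is not computed. It depends on $f$, $g$ and the run, and it equals $X$ when a draw fails. For every $p\in(0,1/2)$, Markov's inequality shows that with probability at least $1-2p$ we have both $\mu(Z)\le\eps/p$ and the squared error bound with an extra factor $1/p$.
\end{rem}

\subsection{Recovery results for particular systems}

We first use the identifier which returns all indices.

\begin{cor}[Tensor trains and product bases]\label{cor:tt}
Suppose that each univariate system has at most $N$ elements, and let $\eps\in(0,1)$. Algorithm~\ref{alg} uses
\[
\mathcal O\big(r^2N\,d^{11}\eps^{-10}\log^2(2rNd/\eps)\big)
\]
samples and expected time polynomial in $r,N,d,1/\eps$. For every $f\in L^2(\mu)$ and $g\in\mathcal T(r,N)$ there is a random set $Z$ with $\E\,\mu(Z)\le\eps$ and
\[
\E\,\|f-\tilde f\|_{L^2(X\setminus Z)}^2\le(1+\eps)\|f-g\|_2^2 .
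\]
In particular, $g$ may be a best $r$-term approximation of $f$ in the product system.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} with $n=\bar n=N$ and $\delta=0$. We have $R=\mathcal O(r\eta^{-3})$, $m=\mathcal O(r\eta^{-5}\log(r/\eta))$ and $m(N,\eta)=\mathcal O(N\eta^{-2}\log(N/\eta))$. A sum of $r$ products has the form \eqref{eq:tt} with diagonal inner factors.
\end{proof}

With the identifier of Theorem~\ref{thm:ident} we obtain the result for real frequencies.

\begin{cor}[Sparse Fourier approximation without periodicity or gaps]\label{cor:fourier}
Let $s,d,N\ge1$ and $\eps,\delta\in(0,1)$. There is a randomized algorithm, with number of samples and expected runtime polynomial in
\[
s,\quad d,\quad1/\eps,\quad\log(2N),\quad\log(2/\delta),
\]
which has the following property. For every $f\in L^2([0,1]^d)$ it returns a trigonometric polynomial $\tilde f$ in the form \eqref{eq:tt} such that
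\[
\Big(\E\,\|f-\tilde f\|_{L^2([0,1]^d\setminus Z)}^2\Big)^{1/2}\le(1+\eps)\,\sigma_{s,N}(f)+\delta\|f\|_2
\]
for a random set $Z$ of expected measure at most $\eps$.
\end{cor}

\begin{proof}
Take $\chi$ and $\Delta$ from Lemma~\ref{lem:window} with $\kappa=\eps/(4d)$ and $\zeta=\delta/(8d)$. Put $w(x)=\prod_\ell\chi(x_\ell)$. Run Algorithm~\ref{alg} on $wf$ with the systems $(\e^{2\pi\ii kt})_{|k|\le N+\Delta}$ and the identifier of Theorem~\ref{thm:ident}. Use the parameters $r=s$, $n=s\lceil2\Delta+1\rceil$, $\eps/2$ and $\delta/2$. The complexity claim follows from Theorems~\ref{thm:ident} and~\ref{thm:main}.

Choose a sum $g$ as in \eqref{eq:sigma} with $\|f-g\|_2\le\sigma_{s,N}(f)+\delta\|f\|_2/8$. Replacing $g$ by the projection of $f$ onto the span of its exponentials, we may assume that $\|g\|_2\le\|f\|_2$.

Let $P_\ell$ be the projection of Lemma~\ref{lem:window} for the $\ell$th components of the frequencies of $g$, acting on variable $\ell$. Put $g'=P_1\cdots P_d(wg)$. This is a sum of $s$ products, so $g'\in\mathcal T(s,n)$. Also $\|g'\|_2\le\|f\|_2$. Applying Lemma~\ref{lem:window} on each line parallel to a coordinate axis gives
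\[
\|wg-g'\|_2\le\sum_{\ell=1}^d\|(I-P_\ell)(wg)\|_2\le d\zeta\|g\|_2\le\delta\|f\|_2/8 .
\]
Hence $\|wf-g'\|_2\le\sigma_{s,N}(f)+\delta\|f\|_2/4$.

Apply Theorem~\ref{thm:main} to $wf$ and $g'$. Add to its exceptional set the complement of $[\kappa,1-\kappa]^d$, which has measure at most $\eps/2$. Outside the enlarged set $wf=f$, and the root mean square error is at most
\[
(1+\eps)\big(\sigma_{s,N}(f)+\delta\|f\|_2/4\big)+\delta\|f\|_2/2\le(1+\eps)\sigma_{s,N}(f)+\delta\|f\|_2. \qedhere
\]
\end{proof}

If $|f|\le H$, the exceptional set can be traded for an additive error. Let $[\tilde f]_H$ be the pointwise projection of $\tilde f$ onto the disc of radius $H$. For every measurable set $Z$,
\begin{equation}\label{eq:clip}
\|f-[\tilde f]_H\|_2^2\le\|f-\tilde f\|_{L^2(X\setminus Z)}^2+4H^2\mu(Z).
\end{equation}

Barron \cite{B} showed that functions whose Fourier transform has a finite first moment admit dimension-free approximation rates. The next corollary computes an approximation in polynomial time. It needs only a logarithmic moment.

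\begin{cor}[Barron functions]\label{cor:barron}
Let $f(x)=c+\int_{\R^d}(\e^{2\pi\ii\xi\cdot x}-1)\,d\omega(\xi)$ on $[0,1]^d$, where $|c|\le1$ and $\int\log(1+\|\xi\|_1)\,d|\omega|(\xi)\le1$. For $\eps\in(0,1)$, one can compute from point values, in expected time polynomial in $d$ and $1/\eps$, a tensor train $\tilde f$ with
\[
\E\,\|f-[\tilde f]_9\|_{L^2([0,1]^d)}^2\le(35\eps)^2 .
\]
\end{cor}

\begin{proof}
The functions $(\e^{2\pi\ii\xi\cdot x}-1)/\log(1+\|\xi\|_1)$ are bounded by $8$ on the cube, because $\min(2\pi u,2)\le8\log(1+u)$ for $u\ge0$. The function $f-c$ is an average of multiples of them with coefficients of modulus at most one. In particular, $|f|\le9$.

Removing the frequencies with $\|\xi\|_1>N:=\e^{1/\eps}$ changes $f$ by at most $2\eps$. Replacing the remaining average by the mean of $\lceil\eps^{-2}\rceil$ independent draws causes a root mean square error of at most $8\eps$. Thus $\sigma_{s,N}(f)\le10\eps$ for $s=\lceil\eps^{-2}\rceil+1$.

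Apply Corollary~\ref{cor:fourier} with $\eps^2$ in place of $\eps$ and with $\delta=\eps$. By \eqref{eq:clip}, the expected squared error is at most $(29\eps)^2+(18\eps)^2\le(35\eps)^2$.
\end{proof}

\begin{cor}[Sums of ridge functions]\label{cor:ridge}
Let $\mu$ be the standard Gaussian measure on $\R^d$, let $|f|\le1$, and let $\eps\in(0,1)$. Let $\mathrm{opt}$ be the $L^2(\mu)$-distance from $f$ to the sums $\sum_{j\le s}\psi_j(w_j\cdot x)$ with unit vectors $w_j$ and $1$-Lipschitz functions $\psi_j$. In expected time polynomial in $s,d,1/\eps$, one can compute from point values a tensor train $\tilde f$ with
\[
\E\,\|f-[\tilde f]_1\|_2^2\le\mathrm{opt}^2+\mathcal O(\eps).
\]
\end{cor}

\begin{proof}
Choose such a sum within $\mathrm{opt}+\eps$ of $f$, and put $q=\lceil2sd/\eps\rceil$. Round each $x_\ell$ to the nearest point $x_\ell'$ of $q^{-1}\Z\cap[-q,q]$. Since $(|t|-q)_+\le t^2/(4q)$, the $L^2$ rounding error is at most $1/q$. Then round each $w_{j,\ell}x'_\ell$ to $q^{-1}\Z$. Altogether the sum changes by at most $3sd/(2q)\le\eps$ in $L^2(\mu)$.

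For each $j$, the rounded partial sums of $w_j\cdot x$ take at most $2dq^2+1$ values. Using these values as matrix indices writes the rounded function in the form \eqref{eq:tt} with rank at most $s(2dq^2+1)$. Its entries are step functions on $2q^2+1$ fixed intervals. Apply Corollary~\ref{cor:tt} with the normalized indicators of these intervals. Finally use \eqref{eq:clip} and $\mathrm{opt}\le1$.
\end{proof}

\begin{rem}
The query algorithms of Diakonikolas, Kane, Kontonis, Tzamos and Zarifis \cite{DKKTZ} cover more general multi-index models. Their runtime is exponential in a power of $1/\eps$, even for a single ridge function.
\end{rem}

\section{Necessity of the exceptional set}\label{sec:lower}

In one dimension, the guarantee of \cite{CKPS} holds on the whole interval. We show that it has no efficient analogue on the whole cube, even if the approximation factor and $1/\delta$ are allowed to be as large as $(3/2)^d$.

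\begin{thm}\label{thm:lower}
Consider any adaptive randomized algorithm which evaluates a function on $[0,1]^d$ at no more than $\frac14\e^{d/128}$ points and returns a function $\tilde f$. There is a nonzero input $f$ with
\[
\sigma_{d+1,1}(f)\le2^{1-d}\|f\|_2\qquad\text{and}\qquad\E\,\|f-\tilde f\|_2^2\ge\tfrac12\|f\|_2^2 .
\]
\end{thm}

\begin{proof}
Write $z=2x-(1,\dots,1)\in[-1,1]^d$. For $v\in\{-1,1\}^d$ put
\[
g_v(x):=\sin^d(v\cdot z/d),\qquad A_v:=\{x:|v\cdot z|>d/8\},\qquad f_v:=g_v\one_{A_v}.
\]
The function $g_v$ is a sum of $d+1$ exponentials with frequencies in $[-1/\pi,1/\pi]^d$.

Every monomial in the expansion of $(v\cdot z)^{2d}$ has a nonnegative integral. The monomial $\prod_\ell z_\ell^2$ contributes $(2d)!\,6^{-d}$. Since $|\sin t|\ge|t|\sin1$ for $|t|\le1$, and $(2d)!\ge(2d/\e)^{2d}$, we get
\[
\|g_v\|_2\ge\Big(\frac{2\sin1}{\e\sqrt6}\Big)^d\ge4^{-d}.
\]
Outside $A_v$ we have $|g_v|\le8^{-d}$. Hence $\|f_v\|_2\ge4^{-d}/2$, and
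\[
\sigma_{d+1,1}(\pm f_v)\le8^{-d}\le2^{1-d}\|f_v\|_2 .
\]
By symmetry, $\|f_v\|_2$ does not depend on $v$.

Fix the random choices of the algorithm and run it on the zero function. For uniformly random $v$, Hoeffding's inequality shows that each of its sample points lies in $A_v$ with probability at most $2\e^{-d/128}$. With probability at least $1/2$, none of them does. The algorithm then returns the same $\tilde f$ for $f_v$ and $-f_v$, and
\[
\tfrac12\big(\|f_v-\tilde f\|_2^2+\|f_v+\tilde f\|_2^2\big)\ge\|f_v\|_2^2 .
\]
Averaging over $v$, the sign and the random choices proves the theorem.
\end{proof}

\end{document}
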